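# Global sharp interface limit of the phase-field Willmore flow in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sharp interface limit of the planar phase-field Willmore flow, for all times and all initial data of bounded energy. Interfaces may collide, cross, or collapse onto one another. A subsequence converges to an evolution of integral varifolds which satisfies the elastic flow equation almost everywhere, with balance of forces and moments across its singular set. The equation contains one additional tension. It vanishes where the multiplicity is one, and elsewhere it is bounded by the bending energy lost in the limit. The main step is to show that a cluster of arbitrarily many interacting layers transmits a bending moment equal to its multiplicity times its curvature.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded smooth domain and $f(u)=\frac14(1-u^2)^2$. This paper concerns the limit $\varepsilon\to0$ of
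$$
\varepsilon^3\partial_t\phi_\varepsilon=\varepsilon^2\Delta\mu_\varepsilon-f''(\phi_\varepsilon)\mu_\varepsilon,\qquad
\varepsilon\mu_\varepsilon=-\varepsilon^2\Delta\phi_\varepsilon+f'(\phi_\varepsilon)\qquad\text{in }\Omega\times(0,\infty),\tag{1.1}
$$
$$
\phi_\varepsilon(\cdot,0)=\phi_{\varepsilon,0},\qquad \phi_\varepsilon=1,\ \ \nabla\phi_\varepsilon=0\quad\text{on }\partial\Omega .\tag{1.2}
$$
This is the gradient flow of
$$\mathcal E_\varepsilon(\phi)=\frac1{2\varepsilon}\int_\Omega\big(\varepsilon\Delta\phi-\varepsilon^{-1}f'(\phi)\big)^2,$$
the approximation of the Willmore energy proposed by Bellettini and Paolini [2], following De Giorgi. Its Γ-convergence at smooth sets, with the diffuse area added, was proved by Röger and Schätzle [23] in dimensions two and three, by Nagase and Tonegawa [21] in the plane, and by Freguglia and Inversi [11] in all dimensions.

Formal expansions [17, 25] predict that the interfaces move by Willmore flow. In the plane this is the elastic flow [8]
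$$V=-\big(\kappa_{ss}+\tfrac12\kappa^3\big)\nu .\tag{1.3}$$
Fei and Liu [10] proved this in dimensions two and three. They assume a smooth embedded limit flow, and initial data within $O(\varepsilon^{7/2})$ of a matched expansion. Y. Chen [6] extended the method to the volume-preserving flow in all dimensions, and radial solutions are constructed in [16].

Smooth embedded evolutions are only part of the picture. There is no comparison principle, and in computations the interfaces collide and form crossings [4, 9]. Bounded energy also allows several layers to converge to the same curve; see [26] for intersecting and parallel layers. For the Allen–Cahn and Cahn–Hilliard equations, the varifold theorems of Ilmanen [14] and X. Chen [5] describe the limit for all times. Fei and Liu [10, Remark 1.1] suggest studying (1.1) in such a framework. We do so here in the plane.

### 1.1. Statement of Main Results

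Set
$$e_\varepsilon(\phi)=\tfrac\varepsilon2|\nabla\phi|^2+\varepsilon^{-1}f(\phi),\qquad \sigma=\int_{-1}^1\sqrt{2f}.$$
We identify an integral $1$-varifold with its weight measure $\mathfrak m$. Its multiplicity is $n$, its unit tangent is $\tau$, its normal is $\nu=\tau^\perp$, and its generalized curvature is $H=\kappa\nu$.

A point of $\operatorname{spt}\mathfrak m$ is *regular* if near it $\mathfrak m$ is a constant multiple of an embedded $C^1$ arc, and *singular* otherwise. If $H\in L^2(\mathfrak m)$, the regular set is open and dense in the support and contains all points of density one [1].

**Definition 1.1.** Let $H,V\in L^2(\mathfrak m;\mathbb R^2)$ and $\lambda\in L^1_{loc}(\mathfrak m)$. We call $V$ an *elastic velocity of $\mathfrak m$ in $\Omega$ with tension $\lambda$* if the following hold in $\Omega$.

**(E1)** Along every oriented $C^2$ curve the approximate derivatives $\kappa_s$ and $\kappa_{ss}$ exist $\mathfrak m$-a.e., and
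$$V=-\big(\kappa_{ss}+\tfrac12\kappa^3+\lambda\kappa\big)\nu\qquad\mathfrak m\text{-a.e.}\tag{1.4}$$

**(E2)** Each component of the regular set is a curve of class $H^4_{loc}$, on which $\lambda$ is constant.

**(E3)** If $X\in C_c^\infty(\Omega;\mathbb R^2)$ and $\nabla X+\nabla X^T=0$ near every singular point, then
$$\int V\cdot X\,d\mathfrak m=\int\Big[\big(\tfrac32|H|^2+\lambda\big)\,\tau\cdot\nabla X\tau-H\cdot\nabla XH-H\cdot\nabla^2X(\tau,\tau)\Big]d\mathfrak m .\tag{1.5}$$

Countably many $C^2$ curves cover $\mathfrak m$-almost all points [18]. So (E1) also governs the singular set, should it have positive length. Condition (E3) says that forces and moments are transmitted across that set. If finitely many arcs issue from an isolated singular point, it gives the balance laws of elastic networks (compare [12]):
$$\sum_i n_i\kappa_i=0,\qquad \sum_i n_i\Big(\partial_s\kappa_i\,\nu_i+\big(\tfrac12\kappa_i^2+\lambda_i\big)\tau_i\Big)=0 .$$

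We extend $\phi_\varepsilon$ by $1$ outside $\Omega$.

**Theorem 1.2.** *Let $\phi_\varepsilon$ solve (1.1)–(1.2) with $\phi_{\varepsilon,0}\in1+H_0^2(\Omega)$ and $\mathcal E_\varepsilon(\phi_{\varepsilon,0})\le E_0$. Then along a subsequence the following hold.*

*(a) For every $t\ge0$, $e_\varepsilon(\phi_\varepsilon(t))\rightharpoonup\sigma\mathfrak m^t$, where $\mathfrak m^t$ is an integral varifold in $\mathbb R^2$ depending weakly continuously on $t$. Moreover $\phi_\varepsilon\to\phi_0$ in $C_{loc}([0,\infty);L^1(\Omega))$, with $\phi_0\in\{\pm1\}$ and $|\nabla\phi_0(t)|\le2\mathfrak m^t$.*

*(b) As measures in space-time,*
$$-\varepsilon\,\partial_t\phi_\varepsilon\nabla\phi_\varepsilon\rightharpoonup\sigma V\mathfrak m^tdt,\qquad \varepsilon^{-1}\mu_\varepsilon^2\rightharpoonup\sigma\mathfrak b^tdt,\qquad \mathfrak b^t\ge|H|^2\mathfrak m^t .$$
*The field $V$ is normal and is a velocity of $(\mathfrak m^t)$ in the sense of [20]:*
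$$\Big|\iint(\partial_t\zeta+V\cdot\nabla\zeta)\,d\mathfrak m^tdt\Big|\le C_T\sup|\zeta|\qquad\text{for all }\zeta\in C_c^1(\mathbb R^2\times(0,T)).$$
*For a.e. $t_1<t_2$,*
$$\tfrac12\mathfrak b^{t_2}(\mathbb R^2)+\int_{t_1}^{t_2}\!\!\int|V|^2d\mathfrak m^tdt\le\tfrac12\mathfrak b^{t_1}(\mathbb R^2)\le E_0/\sigma .$$

*(c) For a.e. $t$, $V(\cdot,t)$ is an elastic velocity of $\mathfrak m^t$ in $\Omega$, with a tension $\lambda^t$ such that*
$$\lambda^t=0\ \text{ where }n=1,\qquad |\lambda^t|\,\mathfrak m^t\le C(E_0,\Omega)\big(\mathfrak b^t-|H|^2\mathfrak m^t\big).\tag{1.6}$$

Parts (a) and (b) follow the compactness theory of Mugnai and Röger [20]. The new statement is the motion law (c). It gives (1.3) unconditionally on the part of multiplicity one. It also gives (1.3) for all multiplicities at almost every time at which the bending energies converge.

We deduce (c) from a time-independent theorem, which also applies to critical points of $\mathcal E_\varepsilon$. Given $\phi$, define $\mu$ as in (1.1) and put
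$$G=\varepsilon^{-3}\big(f''(\phi)\mu-\varepsilon^2\Delta\mu\big),$$
so that the flow reads $\partial_t\phi=-G$.

**Theorem 1.3.** *Let $U\subset\mathbb R^2$ be open and bounded, and let $\phi_\varepsilon\in H^4_{loc}(U)$, $\varepsilon\to0$, satisfy*
$$\sup_\varepsilon\int_U\big(e_\varepsilon(\phi_\varepsilon)+\varepsilon^{-1}\mu_\varepsilon^2+\varepsilon G_\varepsilon^2\big)<\infty .\tag{1.7}$$
*Suppose that $e_\varepsilon\rightharpoonup\sigma\mathfrak m$, $\varepsilon^{-1}\mu_\varepsilon^2\rightharpoonup\sigma\mathfrak b$ and $\varepsilon G_\varepsilon\nabla\phi_\varepsilon\rightharpoonup\sigma V\mathfrak m$. Then $V$ is an elastic velocity of $\mathfrak m$ in $U$. Its tension vanishes where $n=1$ and satisfies $|\lambda|\,\mathfrak m\le C_n(\mathfrak b-|H|^2\mathfrak m)$, where $C_n$ depends only on the multiplicity.*

The limit law determines the evolution until the first collision.

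**Corollary 1.4.** *Let $\Gamma_t\subset\Omega$, $0\le t\le T$, be a smooth solution of (1.3) consisting of finitely many disjoint embedded closed curves. Suppose that $\mathcal E_\varepsilon(\phi_{\varepsilon,0})$ is bounded, that $\phi_{\varepsilon,0}$ converges in $L^1$ to a $\{\pm1\}$-valued function with jump set $\Gamma_0$, and that $\int e_\varepsilon(\phi_{\varepsilon,0})\to\sigma\mathcal H^1(\Gamma_0)$. Then $e_\varepsilon(\phi_\varepsilon(t))\rightharpoonup\sigma\mathcal H^1\llcorner\Gamma_t$ for all $t\in[0,T]$.*

Here the initial bending energies need not converge, and no expansion is involved.

Three questions are not settled. We do not know whether $\lambda$ can actually be nonzero where $n\ge2$. We make no claim of uniqueness after a collision. The proof is two-dimensional and does not apply to surfaces.

### 1.2. Outline of the Proof

The first variation of $\mathcal E_\varepsilon$ contains the product $\mu\nabla^2\phi$. It has size $\varepsilon^{-1}$ in $L^1$, so one cannot pass to the limit in it directly. We work instead with the conserved currents of the rigid motions. For sharp interfaces these are classical [15, 22, 3]. Their fluxes through a cut across the interface are a force $F$ and a bending moment $M$. Equation (1.4) follows from the conservation laws once we know the constitutive law
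$$M=\sigma n\kappa,\qquad F\cdot\tau=-\sigma n\big(\tfrac12\kappa^2+\lambda\big).\tag{1.8}$$

For $n\ge2$ there is a real obstruction to (1.8). Two nearby layers carrying large opposite tensions would produce an extra moment, like the flanges of a beam. So we must bound the tension in every subcluster, at every scale, without knowing the crossings inside it.

In Section 3 we define *ribbons*: clusters of length $r$ and width $O(r^2)$. We show that a ribbon whose width is large compared with its bending energy splits, over a definite fraction of its length, into two ribbons of lower multiplicity.

Splitting is not available at lengths near $\sqrt\varepsilon$. There the layers interact through the Toda system, as for the Allen–Cahn equation [7, 24]. That system has a scaling symmetry, in which a dilation along the layers is compensated by an equal change of all the gaps. In Section 4 we turn this symmetry into an explicit test function, built from $\phi$ and $\partial_y\phi$. It shows that the interaction forces drop out of the tension.

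Section 5 combines the two cases, by a stopping time argument and induction on $n$. Theorem 1.3 is proved in Section 6, and Theorem 1.2 and its corollary in Section 7.

## 2. Preliminaries

### 2.1. Conventions

We work with sequences $\varepsilon\to0$, omit the index, and pass to subsequences freely. Inequalities are meant for all large indices. In Sections 2–5, $C$ is an absolute constant, and $C_n,c_n>0$ depend only on $n$. The constants in $\lesssim$ and $O(\cdot)$ may depend on the sequence but not on the index.

A statement proved for all sequences with given bounds holds uniformly over any family with those bounds: choose the worst member of the family for each index.

### 2.2. Conservation laws

Write $e=e_\varepsilon(\phi)$ and $\xi=\frac\varepsilon2|\nabla\phi|^2-\varepsilon^{-1}f(\phi)$. The Allen–Cahn stress tensor satisfies
$$T=eI-\varepsilon\nabla\phi\otimes\nabla\phi=\varepsilon\nabla^\perp\phi\otimes\nabla^\perp\phi-\xi I,\qquad \operatorname{div}T=\mu\nabla\phi,\qquad\operatorname{tr}T=e-\xi .\tag{2.1}$$
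For an infinitesimal rigid motion $K$ put
$$J_K=\mu\nabla(K\cdot\nabla\phi)-(K\cdot\nabla\phi)\nabla\mu+\frac{\mu^2}{2\varepsilon}K .$$
Since $K\cdot\nabla$ commutes with $\Delta$,
$$\operatorname{div}J_K=\varepsilon G\,K\cdot\nabla\phi .\tag{2.2}$$
The rotation about $p$ is $K_p(q)=(q-p)^\perp$. Note that $K_p-K_{p'}=(p'-p)^\perp$.

In stretched variables, the functions $u=\phi(\varepsilon\,\cdot)$, $v=\varepsilon\mu(\varepsilon\,\cdot)$ and $g=\varepsilon^4G(\varepsilon\,\cdot)$ satisfy
$$-\Delta u+f'(u)=v,\qquad \mathscr Lv=g,\qquad\text{where }\mathscr L=-\Delta+f''(u).$$
Under (1.7), $\|v\|_{L^2}^2\lesssim\varepsilon$ and $\|g\|^2_{L^2}\lesssim\varepsilon^5$. Let $h=h(u)=(1-u^2)/\sqrt2$, so that $f=h^2/2$ and $h'=-\sqrt2u$. Then
$$\mathscr L\nabla u=\nabla v,\qquad \mathscr Lh=h'v+\sqrt2\,(|\nabla u|^2-h^2).\tag{2.3}$$

### 2.3. Varifolds

We use two known theorems.

*Röger–Schätzle* [23, Sections 4 and 5]; see [11] for $H^2_{loc}$ functions. If $\int_U(e+\mu^2/\varepsilon)$ is bounded, $e\rightharpoonup\sigma\mathfrak m$ and $\mu^2/\varepsilon\rightharpoonup\sigma\mathfrak b$, then $\mathfrak m$ is an integral varifold with $|H|^2\mathfrak m\le\mathfrak b$, and
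$$\xi\to0\ \text{ in }L^1_{loc},\qquad \varepsilon\nabla\phi\otimes\nabla\phi\rightharpoonup\sigma\,\nu\otimes\nu\,\mathfrak m,\qquad\mu\nabla\phi\rightharpoonup\sigma H\mathfrak m .\tag{2.4}$$

*Menne* [18, Theorem 1]. An integral $1$-varifold of locally bounded first variation is covered, up to a null set, by countably many $C^2$ curves. On each of them $H$ agrees a.e. with the curvature of the curve.

Let $G$ be any functions with $\varepsilon\int G^2$ bounded. By (2.4) and the Cauchy–Schwarz inequality, each limit of $\varepsilon G\nabla\phi$ has the form $\sigma V\mathfrak m$ with
$$V\cdot\tau=0,\qquad \sigma\int|V|^2d\mathfrak m\le\liminf\varepsilon\int G^2 .\tag{2.5}$$
Testing the first variation with $|\psi|\,(\cdot-p)/|\cdot-p|$ gives Allard's Sobolev inequality [1]. If $\psi\in C_c^1$, and $n(p)\ge1$ is the density at $p\in\operatorname{spt}\mathfrak m$, then
$$2n(p)|\psi(p)|\le\int\big(|\partial_\tau\psi|+|\psi||H|\big)d\mathfrak m .\tag{2.6}$$

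### 2.4. Local estimates

Let $Z=\{|\phi|\le\frac9{10}\}$, $\ell=\varepsilon\log^2\varepsilon$ and $U'=\{p\in U:\operatorname{dist}(p,\partial U)>\ell\}$.

**Lemma 2.1.** *Assume (1.7).*

*(a) If $B_4\subset U/\varepsilon$, then $\|u\|_{H^4(B_1)}+\|u\|_{C^2(B_1)}\le C$ and $\|v\|_{H^2(B_1)}\le C(\|v\|_{L^2(B_2)}+\|g\|_{L^2(B_2)})$.*

*(b) On the tail $\mathcal T=\{p\in U':\operatorname{dist}(p,Z)>\ell\}$ we have $\|u-\operatorname{sign}u\|^2_{H^4(\mathcal T/\varepsilon)}\lesssim\varepsilon^5$.*

*(c) For $E\subset U'$, $\ \int_E\xi_+\lesssim\varepsilon\big(\int_U\mu^2/\varepsilon+\varepsilon^4\big)^{1/2}\big(\int_Ee\big)^{1/2}$.*

*(d) There are an absolute $c_0>0$ and $s_0\gtrsim1$ such that $\int_{B_s(p)}e\ge c_0s$ whenever $p\in Z$, $\varepsilon\le s\le s_0$ and $B_s(p)\subset U'$.*

Part (c) is a form of Modica's inequality [19]. An $O(\varepsilon)$ bound on $\xi_+$ that needs no control of $G$ is proved in [11, Lemma 3.4]. Part (d) is the usual monotonicity argument [13].

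*Proof.* (a) Testing the equation for $u$ with $\zeta^4u$, where $\zeta$ is a cutoff, bounds $u$ in $H^1_{loc}$. Hence $f'(u)$ is bounded in $L^2_{loc}$. Now apply elliptic regularity to $u$, to $v$, and again to $u$.

(b) Suppose $z\ge0$ is bounded and $-\Delta z+z\le q$ on $B_d(p)$. Testing with $e^{-|\cdot-p|}\zeta^2z$ gives
$$\int_{B_{d-1}(p)}e^{-|\cdot-p|}z^2\lesssim\int_{B_d(p)}e^{-|\cdot-p|}q^2+e^{-d/2}.\tag{2.7}$$
Outside $Z$ we have $f''(u)\ge1$ and $f'(u)/(u-\operatorname{sign}u)\ge1$. So (2.7) applies to $(z,q)=(|v|,|g|)$ and to $(|u-\operatorname{sign}u|,|v|)$. Take $d$ comparable to $\log^2\varepsilon$, integrate in $p$, and use elliptic regularity.

(c) Let $P=(|\nabla u|-h)_+$. By (2.3) and Kato's inequality,
$$-\Delta P+\big(2u^2+\sqrt2|\nabla u|\big)P\le|\nabla v|+C|v| .$$
Where $P>0$, the bracket is at least $1+u^2$. Thus (2.7) and (a) give $\|P\|_{L^2(U'/\varepsilon)}\lesssim\|v\|_{L^2}+\varepsilon^{5/2}$. Conclude with $\frac12(|\nabla u|^2-h^2)\le P|\nabla u|$.

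(d) Let $\Theta(s)=s^{-1}\int_{B_s(p)}e$. By (a), $\Theta(\varepsilon)$ is at least an absolute constant. By (2.1) and (c), for $s\ge\varepsilon$,
$$\Theta'(s)\ge-s^{-2}\int_{B_s(p)}\big(\xi_++s|\mu||\nabla\phi|\big)\ge-O(1)\,s^{-1/2}\,\Theta^{1/2}.$$
Integrate from $\varepsilon$ to $s$. ∎

**Cutting.** Suppose that a parabola $y=a(x)$ stays at distance at least $2\ell$ from $Z\cup\partial U$, and let $\varsigma=\pm1$ be the sign of $\phi$ on it. To *cut* $\phi$ on one side of the parabola means to replace it by
$$\varsigma+\chi\big((y-a(x))/\varepsilon\big)(\phi-\varsigma),$$
where $\chi$ is a fixed smooth step function vanishing on that side. By (b), cutting preserves (1.7). By (b) and the trace theorem, the tail contributes $O(\varepsilon^3)$ to the integrals of $e$, $T$, $\mu\nabla\phi$, $\mu^2/\varepsilon$ and $J_K$ over regions and segments, both before and after cutting. We do not record these errors.

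## 3. Constitutive Law: Ribbons and their splitting

Let $r_*=\varepsilon^{1/2-\gamma}$, where $\gamma>0$ is a small absolute constant fixed in Section 4.

**Definition 3.1.** Let $n\ge1$ be an integer, $k\in\mathbb R$ and $\Lambda>0$. A *ribbon with parameters* $(n,k,\Lambda)$ is a sequence of $H^4_{loc}$ functions $\phi$ on strips $\{|x-x_0|<2r\}$, together with parabolas $y=a(x)$. We require $r\to0$, $r\gtrsim r_*$, $a''=k$, $a'(x_0)\to0$, and:

- **(R1)** $\phi$ is identically $1$ or $-1$ on each component of $\{|y-a(x)|\ge\Lambda r^2\}$;
- **(R2)** $\iint e\lesssim r$, $\ \varepsilon\iint G^2\lesssim1$, and $\iint w^2/\varepsilon\le\Lambda^2r$, where $w=\mu-k\varepsilon\phi_y$;
- **(R3)** $\int T_{11}(x_0,y)\,dy\to\sigma n$.

We call $[x_0-r,x_0+r]$ the *base* and $a$ the *axis*. The ribbon is *thin* if $r\lesssim r_*$.

Conditions (R1) and (R2) imply (R3) along a subsequence, for some integer $n\ge0$. Indeed $\iint\mu^2/\varepsilon\lesssim r$. After dilation by $1/r$, the theorem of Röger and Schätzle therefore gives a stationary integral varifold contained in a horizontal line, and its multiplicity is constant. Using also $\partial_x\int T_{11}dy=\int\mu\phi_xdy$, we get
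$$\int T_{11}\,dy\to\sigma n\ \text{ uniformly in }x,\qquad \iint_{|x-x_0|\le1.9r}\big(|\xi|+\varepsilon\phi_x^2\big)=o(r).\tag{3.1}$$

Let $\mathcal F_x[K]=\int J_K(x,y)\cdot(1,0)\,dy$. By (2.2) and (R2),
$$|\mathcal F_x[K]-\mathcal F_{x'}[K]|\lesssim\sqrt r\ \sup\nolimits_{\operatorname{spt}\nabla\phi}|K| .\tag{3.2}$$
Let $\tau,\nu$ be the tangent and normal of the axis at $x_0$. Define the tension, the shear, the moment and the total curvature of a slice by
$$N=\mathcal F_{x_0}[\tau],\qquad Q=\mathcal F_{x_0}[\nu],\qquad M(x)=\mathcal F_x[K_{(x,a(x))}],\qquad S(x)=\int\mu\phi_y\,dy .$$
The following is the diffuse form of (1.8). Its proof is completed in Section 5.

**Proposition 3.2.** *Every ribbon with parameters $(n,k,\Lambda)$ satisfies:*

*(i) $\limsup\big(r|Q|+|M(x_0)-\sigma nk|\big)\le C_n\Lambda$.*

*(ii) $\limsup\big|N+kM(x_0)-\frac12\sigma nk^2\big|\le C_n\Lambda^2$.*

*(iii) The mean of $\min\{|M-S|,1\}$ over the base tends to $0$.*

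*(iv) If $n=1$, $rQ\to0$ and $M(x_0)\to\sigma k$, then $N\to-\frac12\sigma k^2$.*

In the rest of this section we take $x_0=0$ and put
$$z=y-a(x),\qquad \phi_\parallel=\phi_x+a'\phi_y,$$
$$j=T_{12}-a'T_{11}=-\varepsilon\phi_y\phi_\parallel+a'\xi,\qquad q=w\phi_y+k\xi-a'\mu\phi_x .$$
For smooth $\Phi=\Phi(z)$, (2.1) gives
$$\frac d{dx}\int\Phi\,T_{11}\,dy=\int\big(\Phi'j+\Phi\,\mu\phi_x\big)dy,\tag{3.3}$$
$$\frac d{dx}\int\Phi'j\,dy=\int\Big(\Phi''\big(\varepsilon\phi_\parallel^2-(1+a'^2)\xi\big)+\Phi'q\Big)dy .\tag{3.4}$$
By (3.1),
$$\iint_{|x|\le1.9r}|q|\le C_n\Big(r\iint w^2/\varepsilon\Big)^{1/2}+o(r).\tag{3.5}$$

**Lemma 3.3.** *Every ribbon satisfies $\iint_{|x|\le1.8r}\big(\varepsilon\phi_\parallel^2+|\xi|\big)\le C_n\Lambda^2r^3$.*

*Proof.* Take $\Phi=z^2/2$ and a cutoff $\zeta(x)$ between $1.8r$ and $1.9r$. By (3.3) and (3.4),
$$\iint\zeta\big(\varepsilon\phi_\parallel^2-(1+a'^2)\xi\big)=\iint\Big(\tfrac12z^2\big(\zeta''T_{11}+\zeta'\mu\phi_x\big)-\zeta zq\Big)\le C_n\Lambda^2r^3,$$
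where we used $|z|\le\Lambda r^2$. By Lemma 2.1(c), $\iint\zeta\xi_+\lesssim\varepsilon r=o(r^3)$. ∎

Define the *height*
$$\operatorname{ht}(x,s)=\min_{\tilde a''=k}\ \sup\big\{|y'-\tilde a(x')|:(x',y')\in Z,\ |x'-x|<s\big\}.$$

**Lemma 3.4 (Splitting).** *There is $A_n$ with the following property. Suppose a ribbon satisfies*
$$\iint w^2/\varepsilon\le(\Lambda/A_n)^2r,\qquad \operatorname{ht}(0,r)\ge\Lambda r^2/17 .$$
*Then there are $|x_1|\le r$ and $z_1$ such that $Z$ misses $\{|x-x_1|\le c_nr,\ |z-z_1|\le c_n\Lambda r^2\}$. Moreover the integrals of $T_{11}(x_1,\cdot)$ over $\{z>z_1\}$ and over $\{z<z_1\}$ are both at least $c_0/4$.*

*Proof.* It suffices to prove this along a subsequence of any subsequence. Use the coordinates $\hat x=x/r$ and $\hat z=z/(\Lambda r^2)$, with $|\hat x|\le3/2$. For smooth $\Phi$, (3.3), (3.1) and Lemma 3.3 give
$$\Big|\Big[\int\Phi(\hat z)T_{11}\,dy\Big]_{\hat x_1}^{\hat x_2}\Big|\le C_n\operatorname{Lip}(\Phi)\,|\hat x_2-\hat x_1|^{1/2}+o(1).$$
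Hence the slices $T_{11}dy$ converge, for every $\hat x$, to distributions $\rho_{\hat x}$ supported in $[-1,1]$. They are nonnegative, by $T_{11}\ge-\xi_+$ and continuity in $\hat x$. So they are measures of mass $\sigma n$, and they are $\frac12$-Hölder in $\hat x$ for the Wasserstein distance $W_1$, with constant $C_n$.

Let $Z_\infty$ be the Hausdorff limit of $Z$ in these coordinates. By Lemma 2.1(b), $\rho_{\hat x}$ is supported in the slice of $Z_\infty$. Conversely, let points $p\in Z$ converge to $(\hat x,\hat z)$, and take $s=\vartheta\Lambda r^2$ with $\vartheta>0$ fixed. We have $T_{11}=e-\varepsilon\phi_x^2$ and $\varepsilon\phi_x^2\le2\varepsilon\phi_\parallel^2+o(1)e$. Since $r^3=o(s)$, Lemmas 2.1(d) and 3.3 give
$$\int_{B_s(p)}T_{11}\ge(c_0-o(1))s,\qquad\iint_{|x|\le1.8r}(T_{11})_-=o(s).$$
Average over the slices that meet $B_s(p)$, pass to the limit, and let $\vartheta\to0$. This gives $\rho_{\hat x}(\{\hat z\})\ge c_0/2$. Thus each slice of $Z_\infty$ equals $\operatorname{spt}\rho_{\hat x}$ and has at most $2\sigma n/c_0$ points. The slices are therefore $\frac12$-Hölder in $\hat x$ for the Hausdorff distance, with constant $C_n$.

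Now take $\Phi=z$ in (3.3) and (3.4). By (3.5), the barycenter of $\rho_{\hat x}$ is within $C_n/A_n$ of an affine function of $\hat x$. For $A_n$ large, the assumption on the height forces some slice with $|\hat x|\le1$ to have diameter at least $1/40$. That slice has a gap of length $c_n$ between consecutive atoms. By Hölder continuity, the middle half of the gap persists over an interval of length $c_n$. ∎

## 4. Constitutive Law: Thin ribbons

**Proposition 4.1.** *Proposition 3.2 holds for thin ribbons.*

The proof follows three lemmas. We first assume $x_0=0$ and $a=kx^2/2$; a nonzero slope is treated at the end. The lemmas use stretched variables, still called $(x,y)$. There $L=r/\varepsilon$ is comparable to $\varepsilon^{-1/2-\gamma}$, and $u=\pm1$ outside a band $|y|\lesssim\varepsilon^{-2\gamma}$.

We write $X\lessapprox Y$, or $X=\tilde O(Y)$, if $|X|\lesssim\varepsilon^{-C\gamma}Y$. This notation is used finitely many times, and we fix $\gamma$ so that all the exponents $C\gamma$ are below $1/100$.

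The $L^2$ norm on a slice is $\|\cdot\|_y$. The $L^2$ norm over $|x|<bL$ is $\|\cdot\|$, where $b\in(1,1.8)$ is decreased finitely many times. By (R2) and Lemma 3.3,
$$\|v\|\lesssim\varepsilon L^{1/2}\lessapprox\varepsilon^{3/4},\qquad\|u_x\|\lessapprox\varepsilon^{1/4},\qquad\|g\|\lesssim\varepsilon^{5/2}.\tag{4.1}$$
On each slice put
$$\mathscr L_x=-\partial_y^2+f''(u),\qquad R=-u_{yy}+f'(u)=v+u_{xx},\qquad\eta(x)=\|R\|_y,\qquad\xi_1=\tfrac12(u_y^2-h^2).$$
Then
$$\partial_y\xi_1=-u_yR,\qquad|\xi_1|\lessapprox\eta,\qquad h\ge-C\eta .\tag{4.2}$$
The last bound follows by testing the definition of $R$ with $(|u|-1)_+\operatorname{sign}u$.

**Lemma 4.2.** *Pointwise, $|v|+|u_x|+|u_{xx}|+\eta\lessapprox\varepsilon^{1/4}$ and $\|u_x\|_y\lessapprox\varepsilon^{1/2}$. Moreover*
$$\|\eta\|\lessapprox\varepsilon^{3/4},\qquad\|v_x\|+\|\mathscr L_xv\|\lessapprox\varepsilon^{7/8},\qquad\|\mathscr L_xu_x\|\lessapprox\varepsilon^{1/2}.$$

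*Proof.* The first bound follows from (4.1), Lemma 2.1(a), and the local $H^3$ estimate for $\mathscr Lu_x=v_x$.

Next we show that
$$\mathscr L_x\ge-\tilde O(\eta).\tag{4.3}$$
We have $\mathscr L_xh=h'R+2\sqrt2\xi_1$. Solve $-z''+2z=-h'R$ on the slice, so that $|z|\le C\eta$. For $\Psi=h+z+\beta$, with $\beta$ constant,
$$\mathscr L_x\Psi=2\sqrt2\xi_1+(f''(u)-2)z+\beta f''(u).$$
Choose $\beta=\tilde O(\eta)$ large enough. Then $\Psi>0$ and $\Psi\ge h$. Where $|u|\ge\frac9{10}$ we have $\mathscr L_x\Psi\ge0$, and elsewhere $\mathscr L_x\Psi\ge-C\beta\Psi$. This positive supersolution gives (4.3).

Let $\zeta(x)$ be a cutoff at scale $L$, and let $Y=\|\partial_x(\zeta u_x)\|$. Then
$$\|\zeta'u_x\|\lessapprox\varepsilon^{3/4},\qquad \|\zeta\eta\|\lessapprox Y+\varepsilon^{3/4},\qquad\sup_x\|\zeta u_x\|_y^2\le2Y\|u_x\| .$$
Test $\mathscr Lu_x=v_x$ with $\zeta^2u_x$ and use (4.3):
$$Y^2\lessapprox\int\eta\zeta^2\|u_x\|_y^2\,dx+\varepsilon^{3/4}Y+\varepsilon^{3/2}\lessapprox(Y+\varepsilon^{3/4})Y^{1/2}\varepsilon^{3/8}+\varepsilon^{3/4}Y+\varepsilon^{3/2}.$$
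Hence $Y\lessapprox\varepsilon^{3/4}$. This gives $\|u_{xx}\|\lessapprox\varepsilon^{3/4}$ and the bounds on $\|\eta\|$ and $\|u_x\|_y$.

Testing $\mathscr Lv=g$ with $\zeta^2v$ and using (4.3) gives $\|v_x\|\lessapprox\varepsilon^{7/8}$. Finally, apply Caccioppoli's inequality to
$$\mathscr Lv_x=g_x-6uu_xv,\qquad\mathscr Lu_{xx}=v_{xx}-6uu_x^2 .$$
We get $\|v_{xx}\|\lessapprox\varepsilon^{7/8}$ and $\|u_{xxx}\|\lessapprox\varepsilon^{1/2}$. Now use $\mathscr L_xv=v_{xx}+g$ and $\mathscr L_xu_x=u_{xxx}+v_x$. ∎

Let $\delta=\varepsilon^{1/32}$. By (4.2), $|u_y|=h+\tilde O(\eta/\delta)\ge h/2$ on $\{h\ge\delta\}$. So on each slice $\{h>\delta\}$ is a union of *layers* $I_1<\dots<I_{n'}$. On $I_\alpha$, the function $u$ goes monotonically from near $-\varsigma_\alpha$ to near $\varsigma_\alpha$, where the signs $\varsigma_\alpha$ alternate.

The endpoints of the layers are $C^1$ in $x$, so $n'$ is constant. Also $\int u_y^2dy=\sigma n'+\tilde O(\delta^2)$, so $n'=n$ by (3.1). Let $I'_\alpha$ be the *gap* above $I_\alpha$. Let $I_0'$ be the gap below $I_1$, and put $\varsigma_0=-\varsigma_1$.

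For $z$ supported in the band put $[z]=\|z\|_y+\varepsilon^{-1/8}\|\mathscr L_xz\|_y$. This controls the $H^2$ norm of $z$ on the slice. By Lemma 4.2,
$$\|[v]\|\lessapprox\varepsilon^{3/4},\qquad\|[u_x]\|\lessapprox\varepsilon^{1/4}.\tag{4.4}$$

**Lemma 4.3.** *On each slice there are numbers $z_\alpha$ with $|z_\alpha|\le C[z]$ such that*
$$z=z_\alpha u_y+\tilde O(\delta^2[z]),\qquad z_y=z_\alpha f'(u)+\tilde O(\delta^2[z])\qquad\text{on }I_\alpha,$$
*and $|z|\lessapprox\delta[z]$ on $\{h\le3\delta\}$.*

*Proof.* The function $W=u_yz_y-f'(u)z$ satisfies $W_y=-Rz_y-u_y\mathscr L_xz$. So $|W|\lessapprox\delta^4[z]$. On $I_\alpha$ we have
$$(z/u_y)_y=(W+Rz)/u_y^2,\qquad z_y=(W+f'(u)z)/u_y .$$
This gives both expansions, with $z_\alpha$ the value of $z/u_y$ where $u=0$. The last bound follows on the layers. It extends to the gaps by the maximum principle, since $f''(u)\ge1$ there. ∎

The next lemma is the scaling identity mentioned in the introduction.

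**Lemma 4.4.** *If $\zeta=\zeta_0(x/L)$ with $\zeta_0\in C_c^\infty(-1,1)$, then $\iint\zeta\,vR=o(\varepsilon^2L)$.*

*Proof.* Call a term *negligible* if its integral is $\tilde O(\delta\varepsilon^{3/2})$, which is $o(\varepsilon^2L)$. By Lemma 4.2 and (4.4), $\delta[v]\big([v]+\eta+\|u_x\|_y^2\big)$ is negligible.

*Step 1: the test function.* Let $\chi=\chi_0(h/\delta)$, where $\chi_0$ is smooth and monotone, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. On $I_\alpha$ put
$$D=u_y-\varsigma_\alpha h=\tilde O(\eta/\delta),\qquad\iota=\operatorname{sign}(\varsigma_\alpha u).$$
So $\iota=1$ on the upper half of the layer and $\iota=-1$ on the lower half. Define
$$\psi=\alpha u_y+\tfrac\iota2\chi D\ \text{ on }I_\alpha,\qquad\psi=\big(\alpha+\tfrac12\big)u_y-\tfrac12\varsigma_\alpha h\ \text{ on }I'_\alpha .$$
The two formulas agree near the common endpoints, and $\psi=0$ outside the band. Moreover $\|\psi\|^2\lesssim L$. By (2.3),
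$$\mathscr L\psi=\rho v_y+\rho^*\big(h'v+2\sqrt2\xi_1+\sqrt2u_x^2\big)-\tfrac\iota2\big(2\nabla\chi\cdot\nabla D+D\Delta\chi\big).\tag{4.5}$$
Here $\rho=\alpha+\iota\chi/2$ on $I_\alpha$ and $\rho=\alpha+\frac12$ on $I_\alpha'$. The function $\rho^*$ is bounded and supported in $\{h\le3\delta\}$.

*Step 2: $\iint\zeta v\mathscr L\psi=\sqrt2\iint\zeta vR$ up to negligible terms.* The first term of (4.5) contributes $-\frac12\int\rho_yv^2dy$. This and the second term are negligible, because $|v|\lessapprox\delta[v]$ on $\{h\le3\delta\}$.

The $x$-derivatives in the third term give, after an integration by parts,
$$\iint\tfrac\iota2D\big(2(\zeta v)_x\chi_x+\zeta v\chi_{xx}\big).$$
This is negligible, since $|\chi_x|+|\chi_{xx}|\lessapprox\varepsilon^{1/4}\delta^{-2}=\delta^6$.

The $y$-derivatives give $-\int\frac\iota2\chi_y(vD_y-v_yD)\,dy$. We have
$$D_y=-\varsigma_\alpha h'D-R,\qquad u_yD=\xi_1+\tfrac12D^2 .$$
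On the support of $\chi_y$ we also have $|\chi_y|\le C$ and $\varsigma_\alpha h'=-\sqrt2\iota+O(\delta)$. Lemma 4.3 gives $v_y+\varsigma_\alpha h'v=2\varsigma_\alpha h'v_\alpha u_y+\tilde O(\delta^2[v])$. Hence, on that support,
$$vD_y-v_yD=-D(v_y+\varsigma_\alpha h'v)-Rv=2\sqrt2\,\iota\,v_\alpha\xi_1+\tilde O\big(\delta[v](\eta+|R|)\big).$$
By (4.2), $\xi_1$ differs there by $\tilde O(\delta\eta)$ from its value at the adjacent endpoint of $I_\alpha$. The integral of $\chi_y$ over each half of the layer is $\iota$. So, up to negligible terms, the layer contributes
$$-\sqrt2\,v_\alpha\int_{I_\alpha}\partial_y\xi_1\,dy=\sqrt2\int_{I_\alpha}v_\alpha u_yR\,dy .$$
By Lemma 4.3, the sum over $\alpha$ differs negligibly from $\sqrt2\int vR\,dy$.

*Step 3.* Since $\mathscr Lv=g$,
$$\iint\zeta v\mathscr L\psi=\iint\big(\zeta g\psi+\zeta''v\psi+2\zeta'v\psi_x\big).$$
The first term is negligible. The second is $O(\varepsilon/L)$, which is $o(\varepsilon^2L)$ because $\varepsilon L^2\to\infty$.

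For the third, note that $|\psi_x|\lessapprox[u_x]$ everywhere, and that $\psi_x=\alpha u_{xy}$ on $I_\alpha\cap\{h>3\delta\}$. Apply Lemma 4.3 to $v$ and to $u_x$. The integral of $u_yf'(u)$ over $I_\alpha\cap\{h>3\delta\}$ vanishes, so
$$\int v\psi_x\,dy=\tilde O(\delta[v][u_x]).$$
By (4.4) and $|\zeta'|\lesssim\varepsilon^{1/2}$, the third term is negligible. ∎

*Proof of Proposition 4.1.* In the original variables,
$$N+o(1)=\int\Big(\mu\phi_{xx}-\phi_x\mu_x+\frac{\mu^2}{2\varepsilon}\Big)dy,\qquad S-M=\int(y-a)\Big(\mu\phi_{xx}-\phi_x\mu_x+\frac{\mu^2}{2\varepsilon}\Big)dy .\tag{4.6}$$
By Lemma 4.2, the root mean square of $S-M$ is $\tilde O(\varepsilon^{-1}L^{-1/2}\varepsilon^{1/4}\varepsilon^{3/4})=\tilde O(\varepsilon^{1/4})$. This proves (iii).

Let $\zeta=r^{-1}\zeta_0(x/r)$, with $\zeta_0\in C_c^\infty(-1,1)$ even and $\int\zeta_0=1$. In stretched variables,
$$vu_{xx}-u_xv_x+\tfrac12v^2=-(vu_x)_x-\tfrac32v^2+2vR .$$
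So (4.6) and Lemma 4.4 give
$$N=\iint\Big(\zeta'\mu\phi_x-\tfrac32\zeta\,\mu^2/\varepsilon\Big)+o(1).\tag{4.7}$$
By Lemma 3.3, $N$ is bounded. Then (3.2) gives $M(x)=M(0)-Qx+o(1)$.

Put $\bar w=\int w\phi_y\,dy$. By (3.1), $\bar w=S-\sigma nk+o(1)$ in mean. Hence
$$\bar w=M(0)-\sigma nk-Qx+o(1)\quad\text{in mean.}\tag{4.8}$$
The mean of $|\bar w|$ is at most $C_n\Lambda$, so (i) follows.

Next, write
$$\int\mu\phi_x\,dy=\int\big(w\phi_\parallel-kj+ka'\xi\big)dy-kxS,$$
$$\int\mu^2/\varepsilon\,dy=\int w^2/\varepsilon\,dy+2k\bar w+k^2\int\varepsilon\phi_y^2\,dy .$$
By (3.4), $\frac d{dx}\int j\,dy=\bar w+o(1)$ in mean. Since $\zeta$ is even, (4.8) gives
$$\int\zeta\bar w\,dx=M(0)-\sigma nk+o(1),\qquad-\int\zeta'xS\,dx=M(0)+o(1).$$
Inserting these into (4.7), we obtain
$$N+kM(0)-\tfrac12\sigma nk^2=\iint\Big(\zeta'w\phi_\parallel-\tfrac32\zeta\,w^2/\varepsilon\Big)+o(1).\tag{4.9}$$
With Lemma 3.3 this proves (ii).

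Under the assumptions of (iv), $S\to\sigma k$ in mean square. There is one layer, so Lemma 4.3 gives $v=v_1u_y+\tilde O(\delta[v])$ on the whole slice, and $\varepsilon S=\sigma v_1+\tilde O(\delta[v])$. Thus $v-\varepsilon ku_y$ has squared norm $o(\varepsilon^2L)$ over the base. That is, $\iint_{|x|<r}w^2/\varepsilon=o(r)$, and (4.9) gives (iv).

Finally, let $a'(x_0)\ne0$. Rotate the plane to make this slope zero. The rotation angle tends to zero, so we obtain a ribbon with axis $kx^2/2$ and parameters $(n,k,2\Lambda)$. Its strip is shorter by $o(r)$, which does not affect the argument.

By (2.2), the fluxes through the old and new vertical cuts through a point of the axis differ by $o(1)$. The quantity $S$ is the integral of $\mu\,d\phi$ along the cut. By Stokes' theorem and Lemma 4.2, its two versions differ in mean by
$$\tilde O\Big(\varepsilon^{-1}L^{-1}\big(\|v_x\|\|u_y\|+\|v_y\|\|u_x\|\big)\Big)=\tilde O(\varepsilon^{1/8}).$$
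So (i)–(iv) transfer to the original ribbon. ∎

## 5. Constitutive Law: Proof of Proposition 3.2

We use induction on $n$. By Proposition 4.1 we may assume $r/r_*\to\infty$. Take $x_0=0$.

*Step 1: stopping.* By the maximal theorem, there is a set $\mathcal G\subset[-0.9r,0.9r]$, omitting measure at most $r/10$ of this interval, such that
$$\iint_{|x'-x|<s}w^2/\varepsilon\le C\Lambda^2s,\qquad\iint_{|x'-x|<s}e\lesssim s\qquad(x\in\mathcal G,\ s\le r).\tag{5.1}$$
Fix a large $A=A(n)$. For $x\in\mathcal G$, let $s(x)$ be the largest $s\in\{2^{-i}r:i\ge0\}$ such that $\operatorname{ht}(x,s)>A\Lambda s^2$ or $s\le r_*$. By (R1), $r_*/2<s(x)\le r/\sqrt A$. By maximality,
$$\operatorname{ht}(x,s)\le A\Lambda s^2\qquad\text{for all }s=2^{-i}r\ge2s(x).\tag{5.2}$$

By (3.1) and Lemma 2.1(b), every slice with $|x|\le1.9r$ passes within $\ell$ of $Z$. So the optimal parabolas at consecutive scales $s$ and $2s$ in (5.2) differ by at most $CA\Lambda s^2$ in value and $CA\Lambda s$ in slope. Summing over the scales, each such parabola $\tilde a$ satisfies, on its own interval,
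$$|\tilde a-a|\le C_n\Lambda r^2,\qquad|\tilde a'-a'|\le C_n\Lambda r .\tag{5.3}$$

Let $s=s(x)$, and let $\tilde a$ be optimal at scale $4s$. Restrict $\phi$ to $|x'-x|<2s$ and cut it above and below $Z$. This gives a ribbon with axis $\tilde a$ and parameters $(n,k,17A\Lambda)$. There are two cases.

- If $s\le r_*$, this ribbon is thin, and Proposition 4.1 applies.
- Otherwise $\operatorname{ht}(x,s)>A\Lambda s^2$. By (5.1), Lemma 3.4 applies if $A$ is large. Cutting along the gap, over an interval of length $c_ns$, produces two ribbons with axis $\tilde a$. Their multiplicities are positive and add up to $n$. The quantities $N,Q,M,S$ add, so the induction hypothesis applies. This case cannot occur when $n=1$.

In both cases we find a dyadic subinterval $J(x)$ of $[-r,r]$ such that
$$J(x)\subset[x-2s(x),x+2s(x)],\qquad|J(x)|\ge c_ns(x).\tag{5.4}$$
It is the base of a ribbon with axis $\tilde a$ and parameters $(n,k,C_n\Lambda)$ for which (i)–(iv) hold, uniformly in $x\in\mathcal G$.

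*Step 2: proof of (i), (ii) and (iv).* Choose $x_\pm\in\mathcal G$ with $\pm x_\pm\ge r/2$. Let $p_\pm$ and $\tau_\pm$ be the centers and tangents of the axes over $J(x_\pm)$. Put $p_0=(0,a(0))$, $\mathcal F=\mathcal F_0$ and $F=N\tau+Q\nu$. By Step 1 and (3.2),
$$|\mathcal F[K_{p_\pm}]-\sigma nk|\le C_n\Lambda,\qquad\big|\mathcal F[\tau_++kK_{p_+}]-\tfrac12\sigma nk^2\big|\le C_n\Lambda^2 .\tag{5.5}$$
Hence $|F\cdot(p_+-p_-)^\perp|\le C_n\Lambda$ and $|F\cdot\tau_+|\lesssim1$. By (5.3), these say that
$$r|Q|\le C_n\Lambda+O(r^2)|N|,\qquad|N|\lesssim1+r|Q| .$$
So $N$ is bounded and $r|Q|\le C_n\Lambda$. Since $M(0)=\mathcal F[K_{p_+}]+F\cdot(p_+-p_0)^\perp$, we obtain (i).

By (5.3), the constant vector
$$(\tau_++kK_{p_+})-(\tau+kK_{p_0})=\tau_+-\tau-k(p_+-p_0)^\perp$$
has length at most $C_n\Lambda r$. Its product with $F$ is therefore at most $C_n\Lambda^2$ in absolute value, and (5.5) gives (ii).

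If $rQ\to0$, the same comparisons show that $N$ and $M$ differ by $o(1)$ from their counterparts over $J(x_+)$. Also the shear there, multiplied by $|J(x_+)|$, tends to zero. So (iv) is inherited from that ribbon.

*Step 3: proof of (iii).* Let $\beta\in[0,1]$ be the supremum, over all ribbons of multiplicity $n$, of the upper limit of the mean in (iii).

Consider the maximal intervals among the $J(x)$. They do not overlap, and by (5.4) their $C_n$-fold enlargements cover $\mathcal G$. So they fill a fraction at least $c_n$ of the base. Write the rest of the base as a union of maximal dyadic intervals $I$ of length at most $r/2$.

Each such $I$ is the base of a ribbon of multiplicity $n$, with bounds independent of $I$. If $|I|\ge c_nr$, we keep the axis $a$. Otherwise the parent of $I$ contains some $J(x)$. Then $3I\subset[x-s,x+s]$ for a dyadic $s$ with $2s(x)\le s\le C_n|I|$, and we use (5.1)–(5.3) and cut.

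Replacing the axis $a$ by $\tilde a$ changes $M$ by $O(r^2)|F|$, which is $o(1)$ by Step 2. So the mean of $\min\{|M-S|,1\}$ is $o(1)$ on the intervals $J(x)$, and at most $\beta+o(1)$ on the intervals $I$, uniformly. Its upper limit over the whole base is thus at most $(1-c_n)\beta$.

The constant $c_n$ does not depend on the ribbon. Therefore $\beta\le(1-c_n)\beta$, and $\beta=0$. ∎

## 6. Proof of Theorem 1.3

Call $p\in\operatorname{spt}\mathfrak m$ *good* if the following hold.

- The point $p$ lies on a $C^2$ curve $\Gamma$ with curvature $H(p)$ at $p$, and $|\mathfrak m-n(p)\mathcal H^1\llcorner\Gamma|(B_\rho(p))=o(\rho)$.
- It is an $L^2(\mathfrak m)$-Lebesgue point of $H$ and $V$.
- The density $\mathfrak d(p)=\frac{d\mathfrak b}{d\mathfrak m}(p)-|H(p)|^2$ exists and is finite.

By Menne's theorem, $\mathfrak m$-a.e. point is good.

**Lemma 6.1.** *If $p$ is good, then $\operatorname{spt}\mathfrak m\cap B_\rho(p)$ lies within $o(\rho^2)$ of $\Gamma$.*

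*Proof.* Let $z$ be the height above $\Gamma$ in graph coordinates at $p$. Let $\omega(\rho)$ be the supremum of $|z|$ on $\operatorname{spt}\mathfrak m\cap B_\rho(p)$. The integral of $1+|H|$ over $B_\rho(p)\cap\{z\ne0\}$ is $o(\rho)$. Test the first variation with $\zeta^2z\nabla z$, where $\zeta$ is a cutoff between $B_{\rho/2}(p)$ and $B_\rho(p)$:
$$\int\zeta^2|\partial_\tau z|^2d\mathfrak m\le o(\rho)\big(\omega^2/\rho^2+\omega\big).$$
We have $\partial_\tau z=0$ a.e. on $\{z=0\}$. So (2.6), applied to $\zeta z$, yields $\omega(\rho/2)\le o(1)\big(\omega(\rho)+\rho^2\big)$. Iterating gives $\omega(\rho)=o(\rho^2)$. ∎

A *cut at $p$* is a segment through $p$ that is transversal to $\tau(p)$ and meets $\operatorname{spt}\mathfrak m$ only at $p$. Let $\mathcal F^\varepsilon[K]$ be the flux of $J_K$ through it, in the direction of $\tau(p)$.

**Lemma 6.2.** *For a cut at a good point $p$,*
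$$\mathcal F^\varepsilon[K_p]\to\sigma n\kappa,\qquad\limsup\big|\mathcal F^\varepsilon[\tau]+\tfrac12\sigma n\kappa^2\big|\le C_n\,\mathfrak d(p).$$
*If $n=1$ and $\mathcal F^\varepsilon[\nu]$ is bounded, then $\mathcal F^\varepsilon[\tau]\to-\frac12\sigma\kappa^2$.*

*Proof.* Take $p=0$, $\tau=(1,0)$, $k=\kappa(p)$ and $a=kx^2/2$. By Lemma 2.1(d), $Z$ accumulates in $U$ only on $\operatorname{spt}\mathfrak m$. Expanding $w^2$ and using (2.4),
$$\limsup_{r\to0}\ \limsup_{\varepsilon\to0}\ \frac1r\iint_{(-2r,2r)^2}w^2/\varepsilon\le4\sigma n\,\mathfrak d(p).$$
Fix $\Lambda^2>4\sigma n\mathfrak d(p)$, and let $r\to0$ slowly enough with $\varepsilon$. By Lemma 6.1, cutting above and below gives a ribbon with parameters $(n,k,\Lambda)$. By (2.4), the mean of $S$ over its base tends to $\sigma nk$. By (2.2) and the tail estimate, $\mathcal F^\varepsilon$ differs by $o(1)$ from the flux $\mathcal F_0$ of this ribbon.

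By Proposition 3.2(i) and (ii), $M(x)=M(0)-Qx+o(1)$, and $M$ is bounded. The functions $S(r\,\cdot)$ are equi-integrable, by (3.1) and
$$S^2\le\int\mu^2/\varepsilon\,dy\int\varepsilon\phi_y^2\,dy .$$
So by (iii), the means of $M$ and $S$ have the same limit, and $M(0)\to\sigma nk$. The other claims now follow from (ii) and (iv). ∎

*Proof of Theorem 1.3.* *Step 1: convergence of the fluxes.* From a countable dense family of rectangles, with all directions represented densely, keep those $\mathcal B\Subset U$ whose closed top and bottom sides miss $\operatorname{spt}\mathfrak m$. Let $E_{\mathcal B}$ be the set of good points at which the vertical slice of $\mathcal B$ is a cut. By Lemma 6.1, these sets cover all good points. Discard those of measure zero.

Let $\mathcal F_x^\varepsilon$ be the flux through the slice of $\mathcal B$ at $x$. By (2.2), $\mathcal F_x^\varepsilon-\mathcal F^\varepsilon_{x'}$ is bounded. Choose $p,p'\in E_{\mathcal B}$ with $(p-p')\cdot\tau(p)\ne0$. Then $K_p$, $K_{p'}$ and $\tau(p)$ span the rigid motions. So Lemma 6.2 shows that $\mathcal F^\varepsilon_x$ is bounded.

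Along a diagonal subsequence, $\mathcal F_x^\varepsilon\to\mathcal F_x$ for every $\mathcal B$ and every $\mathfrak m$-null slice, and
$$\mathcal F_{x'}[K]-\mathcal F_x[K]=\sigma\int_{\mathcal B\cap\{x<\,\cdot\,<x'\}}K\cdot V\,d\mathfrak m .\tag{6.1}$$
Let $F\in\mathbb R^2$ represent $\mathcal F_x$ on translations. By (2.2), all cuts at the same point carry the same limit flux. So we may define $\lambda$ almost everywhere by the second identity in
$$\mathcal F_x[K_p]=\sigma n\kappa,\qquad F\cdot\tau=-\sigma n\big(\tfrac12\kappa^2+\lambda\big).\tag{6.2}$$
Lemma 6.2 gives the first identity. It also gives $|\lambda|\le C_n\mathfrak d$, and $\lambda=0$ where $n=1$.

*Step 2: (E1) and (E2).* Let $p(s)$ be a $C^2$ curve parametrized by arclength. By (6.1), $\mathcal F_x$ has bounded variation in $x$. At a.e. $s$ with $p(s)\in E_{\mathcal B}$, its derivative along the curve is $K\mapsto\sigma n\,K(p)\cdot V(p)$. Also $\partial_sK_{p(s)}=-\nu$ and $K_p(p)=0$. Hence
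$$\partial_s\big(\mathcal F_x[K_p]\big)=-F\cdot\nu,\qquad\partial_sF=\sigma nV .$$
The integer $n$ is approximately constant at a.e. point. So (6.2) can be differentiated twice in the approximate sense:
$$\sigma n\kappa_s=-F\cdot\nu,\qquad\sigma n\kappa_{ss}=-\sigma nV\cdot\nu+\kappa\,F\cdot\tau .$$
Together with (2.5), this is (1.4).

A regular arc is locally the whole support in some $\mathcal B$, and a graph there. By (6.1), $\mathcal F_x$ is then of class $H^1$. So the identities above hold in the Sobolev sense, and $\kappa\in H^2_{loc}$. Moreover
$$\partial_s(F\cdot\tau)=\kappa\,F\cdot\nu=-\sigma n\kappa\kappa_s ,$$
so $\lambda$ is constant on the arc. This proves (E2).

*Step 3: (E3).* The support of $\nabla X+\nabla X^T$ meets $\operatorname{spt}\mathfrak m$ in a compact set of regular points. Cover this set by finitely many disjoint regular arcs or closed curves. Choose the arcs so that $X$ is a rigid motion near their endpoints. On each of them,
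$$F=-\sigma n\big(\kappa_s\nu+(\tfrac12\kappa^2+\lambda)\tau\big).$$
Integrate $\sigma nV\cdot X=\partial_sF\cdot X$ by parts twice, using $X_{ss}=\nabla^2X(\tau,\tau)+\kappa\nabla X\nu$. This gives $\sigma$ times the right side of (1.5), plus the endpoint terms
$$F\cdot X+\sigma n\kappa\,\nu\cdot X_s=\mathcal F[X].$$

Near the rest of $\operatorname{spt}\mathfrak m$, the field $X$ is locally a rigid motion. So the integrand on the right of (1.5) vanishes there, and (2.2) holds with $K=X$. Apply the divergence theorem on a neighborhood of this part whose boundary meets $\operatorname{spt}\mathfrak m\cap\operatorname{spt}X$ only in cuts at the endpoints. The tail contributes nothing in the limit. Hence the integral of $\sigma V\cdot X$ over this part cancels the endpoint terms. ∎

## 7. Proof of Theorem 1.2

For fixed $\varepsilon$, equation (1.1) is semilinear with principal part $\partial_t+\Delta^2$. Its lower order terms are locally Lipschitz from $H^2$ to $L^2$, and $\mathcal E_\varepsilon$ controls the $H^2$ norm. By standard theory there is a unique global solution in $H^1_{loc}([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^4)$, and
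$$\mathcal E_\varepsilon(\phi_\varepsilon(t))+\sigma\int_0^t\mathcal D_\varepsilon\,dt=\mathcal E_\varepsilon(\phi_{\varepsilon,0}),\qquad\mathcal D_\varepsilon=\frac\varepsilon\sigma\int_\Omega(\partial_t\phi_\varepsilon)^2 .\tag{7.1}$$

*Step 1: compactness.* We use X. Chen's estimate [5, Theorem 3.6]. For small $\varepsilon$, every $\phi\in H^2(\Omega)$ with vanishing normal derivative satisfies
$$\int_\Omega\xi_+\le\frac12\int_\Omega e+C(\Omega)\,\varepsilon\int_\Omega\mu^2 .$$
By (2.1) and (1.2), $\int(e-\xi)=-\int\mu\,p\cdot\nabla\phi\,dp$. Together these give $\int e\le C(E_0,\Omega)$ for all $t$.

For $\zeta\in C^1$ we have
$$\frac d{dt}\int\zeta e=\int\big(e\,\partial_t\zeta-\varepsilon\,\partial_t\phi\,\nabla\zeta\cdot\nabla\phi+\zeta\mu\,\partial_t\phi\big).\tag{7.2}$$
By (7.1), the functions $t\mapsto\int\zeta e$ are uniformly $\frac12$-Hölder. So along a subsequence, $e\rightharpoonup\sigma\mathfrak m^t$ for all $t$. By the theorem of Röger and Schätzle on $\mathbb R^2$, $\mathfrak m^t$ is integral and $\int|H|^2d\mathfrak m^t\le2E_0/\sigma$. By (2.6), $n\le C(E_0,\Omega)$.

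Let $\Xi(u)=\int_0^u|h|$. Then $|\nabla\Xi(\phi)|\le e$ and $\int|\partial_t\Xi(\phi)|\lesssim\mathcal D_\varepsilon^{1/2}$. The Arzelà–Ascoli theorem gives the convergence of $\phi_\varepsilon$, which completes (a).

Put $\mathfrak v_\varepsilon^t=-\sigma^{-1}\varepsilon\,\partial_t\phi_\varepsilon\nabla\phi_\varepsilon$ and $\mathfrak b_\varepsilon^t=(\sigma\varepsilon)^{-1}\mu_\varepsilon^2$. Their masses are bounded in $L^2$ and in $L^\infty$ of time respectively. Along a further subsequence they converge weakly in space-time to $\mathfrak v^tdt$ and $\mathfrak b^tdt$. We may also assume that $\mathcal D_\varepsilon dt$ converges to a measure, and we let $\mathcal D(t)$ be the density of its absolutely continuous part. By Helly's theorem, we may assume that $\mathcal E_\varepsilon(\phi_\varepsilon(t))$ converges for every $t$.

*Step 2: the motion law.* Theorem 1.3 applies only along subsequences that depend on $t$. We remove this dependence by convexity.

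Let $\mathcal K_t$ be the set of pairs $(V\mathfrak m^t,\mathfrak b)$ of measures on $\overline\Omega$ such that:

- $V\in L^2(\mathfrak m^t)$ is normal;
- $\mathfrak b\ge|H|^2\mathfrak m^t$ and $\mathfrak b(\overline\Omega)\le2E_0/\sigma$;
- $V$ is an elastic velocity of $\mathfrak m^t$ in $\Omega$, with a tension satisfying (1.6) for $\mathfrak b$.

Let $\Psi_t=\int|V|^2d\mathfrak m^t$ on $\mathcal K_t$, and $\Psi_t=+\infty$ elsewhere. For fixed $\mathfrak m^t$, the conditions (E1)–(E3) are affine in $(V,\lambda)$. So $\Psi_t$ is convex.

Its sublevel sets are weakly-$*$ compact. Indeed, let $V_i\rightharpoonup V$ in $L^2(\mathfrak m^t)$ and $\mathfrak b_i\rightharpoonup\mathfrak b$, with tensions $\lambda_i$. On each regular component the constants $\lambda_i$ are bounded by (1.6), so they converge along a diagonal subsequence. On each set $\{|\kappa|>\vartheta\}$, $\vartheta>0$, the $\lambda_i$ converge weakly by (1.4). Set $\lambda=0$ on what remains. Then (E1)–(E3) pass to the limit, and so does (1.6), by lower semicontinuity.

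For continuous $X$ and $\zeta$ on $\overline\Omega$, let
$$\Phi_\varepsilon(t)=\langle\mathfrak v_\varepsilon^t,X\rangle+\langle\mathfrak b_\varepsilon^t,\zeta\rangle-\mathcal D_\varepsilon(t)\le O(1)-\tfrac12\mathcal D_\varepsilon(t).$$
By Fatou's lemma, $\liminf\mathcal D_\varepsilon(t)<\infty$ for a.e. $t$. For such $t$, $\mathcal D_\varepsilon(t)$ is bounded along a subsequence realizing $\limsup\Phi_\varepsilon(t)$. Theorem 1.3 and (2.5) then show that $\mathcal K_t\ne\emptyset$ and
$$\limsup\Phi_\varepsilon(t)\le\Psi_t^*(X,\zeta),$$
where $\Psi_t^*$ is the Legendre transform. Fatou's lemma on time intervals, followed by Lebesgue differentiation, gives
$$\langle\mathfrak v^t,X\rangle+\langle\mathfrak b^t,\zeta\rangle-\mathcal D(t)\le\limsup\Phi_\varepsilon(t)\le\Psi_t^*(X,\zeta)\qquad\text{for a.e. }t .$$
Outside one null set of times, this holds for a countable dense set of $(X,\zeta)$. It then holds for all $(X,\zeta)$, since $\Psi_t^*$ is locally Lipschitz. Therefore
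$$\Psi_t(\mathfrak v^t,\mathfrak b^t)=\Psi_t^{**}(\mathfrak v^t,\mathfrak b^t)\le\mathcal D(t).$$
Thus $(\mathfrak v^t,\mathfrak b^t)\in\mathcal K_t$, which is (c), and $\int|V|^2d\mathfrak m^t\le\mathcal D(t)$. Part (b) follows by passing to the limit in (7.1) and (7.2). ∎

*Proof of Corollary 1.4.* Consider any limit given by Theorem 1.2. By (a) and the convergence of the length, $\mathfrak m^0=\mathcal H^1\llcorner\Gamma_0$. Suppose that up to time $t_0<T$ we have $\mathfrak m^t=\mathcal H^1\llcorner\Gamma_t$ and $\phi_0(t)$ jumps across $\Gamma_t$. By continuity in time, it suffices to extend this slightly beyond $t_0$.

For $t$ near $t_0$ we apply Allard's regularity theorem [1], using weak continuity and the bound on $\int|H|^2$. It shows that $\mathfrak m^t$ is a normal graph over $\Gamma_t$ with multiplicity one. Its height $\varrho$ is bounded in $H^2$ and small in $C^1$. By continuity in $L^1$, $\phi_0(t)$ jumps across this graph, so $\nabla\phi_0=2\nu\,\mathfrak m^t$ for a suitable orientation.

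For continuous vector fields $Y$, (2.4) gives
$$\iint\big(\varepsilon^{-1/2}|h(\phi)|-\varepsilon^{1/2}Y\cdot\nabla\phi\big)^2\to\sigma\iint(1-Y\cdot\nu)^2\,d\mathfrak m^tdt .$$
Pass to the limit in $\partial_t\Xi(\phi)=|h(\phi)|\partial_t\phi$, and let $Y$ approximate $\nu$. We find $\partial_t\phi_0=-V\cdot\nabla\phi_0$. So $\partial_t\varrho\in L^2$, and the graph moves with velocity $V$. By Theorem 1.2(c), it solves (1.3).

Fix a smooth parametrization of $\Gamma_t$, with parameter $s$. The equation takes the form
$$a_1\,\partial_t\varrho+a_2=-\mathcal W'(\varrho),\qquad\mathcal W(\varrho)=\tfrac12\int(a_3\varrho_{ss}+a_4)^2\,ds .$$
Here the $a_i$ are smooth functions of $(s,t,\varrho,\varrho_s)$, with $a_1,a_3>0$, and $\varrho=0$ is a solution. Subtract the equation for $\varrho=0$ and test with $\varrho$. Since $\varrho$ is small in $C^1$, there is $c>0$ such that
$$\frac d{dt}\int a_1(s,t,0,0)\varrho^2\,ds+c\|\varrho\|_{H^2}^2\lesssim\|\varrho\|_{H^1}^2+\|\partial_t\varrho\|_{L^2}\|\varrho\|_{L^\infty}\|\varrho\|_{H^1}.$$
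By interpolation, $\|\varrho\|_{L^\infty}\|\varrho\|_{H^1}\lesssim\|\varrho\|_{L^2}^{5/4}\|\varrho\|_{H^2}^{3/4}$. After absorbing the $H^2$ norm, the right side is bounded by a multiple of $\big(1+\|\partial_t\varrho\|_{L^2}^{8/5}\big)\|\varrho\|_{L^2}^2$. Grönwall's inequality gives $\varrho=0$.

The limit is therefore unique, and the whole family converges. ∎
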